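\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\one{\mathbf 1}
\DeclareMathOperator*{\avg}{avg}

\title{$1$-factorisations of sparse pseudo-random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine exactly the chromatic index of every nearly regular $k$-uniform hypergraph which has small codegrees, has evenly distributed edges between sets of linear size, and on which the random walk mixes in a bounded number of steps. The degree may be any positive power of the number $n$ of vertices.

In particular, a large regular $k$-graph of density $p$ with $k\mid n$ decomposes into perfect matchings if, for some fixed $\gamma>0$, its second eigenvalue is $o(p^{1+\gamma}n^{k/2})$. The exponent of $p$ cannot be lowered below $1$. This is a hypergraph analogue of a theorem of Ferber and Jain. For a single perfect matching, Lenz and Mubayi needed the exponent $16$ (with $k=3$) and H\`an, Han and Morris the exponent $k/2+1$. It also follows that every large quasi-random block design whose block size divides its order is resolvable.
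\end{abstract}
\maketitle

\section{Introduction}

Since the work of Thomason~\cite{Tho}, a basic question about pseudo-random graphs has been which spanning structures are forced by an even distribution of edges. Perfect matchings are the first test case, and the strongest statement one can make about them is that the graph has a \emph{$1$-factorisation}, a partition of its edges into perfect matchings. Ferber and Jain~\cite{FJ} proved that a $d$-regular graph of even order has one if $d$ is large and its second eigenvalue is at most $d^{1-\gamma}$. This paper concerns the same question for hypergraphs, where the theorems of Hall, Tutte and Vizing are not available.

\subsection*{Pseudo-random hypergraphs}
Let $H=(V,E)$ be a $k$-uniform hypergraph, or \emph{$k$-graph}, on $n$ vertices. Its \emph{density} is $p(H)=k!\,|E|/n^k$. For $A_1,\dots,A_k\subseteq V$ let $e(A_1,\dots,A_k)$ be the number of ordered edges in $A_1\times\dots\times A_k$. The \emph{second eigenvalue} of $H$, which goes back to Friedman and Wigderson~\cite{FW}, is
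\[
\lambda(H)=\max_{\|f_1\|_2=\dots=\|f_k\|_2=1}\Big|\sum_{x\in V^k}\big(\one_{\{x_1,\dots,x_k\}\in E}-p(H)\big)f_1(x_1)\cdots f_k(x_k)\Big|.
\]
H\`an, Han and Morris~\cite{HHM} use a weaker notion. They call $H$ \emph{$(p,\alpha,\eps)$-pseudo-random} if $e(A_1,\dots,A_k)=(1\pm\eps)p\prod|A_i|$ whenever $\prod|A_i|\ge\alpha n^k$.

Lenz and Mubayi~\cite{LM} found perfect matchings in dense quasi-random $k$-graphs and, under a codegree condition, in $3$-graphs of density $p$ with $\lambda(H)\le\eps p^{16}n^{3/2}$. This was improved as follows.

\begin{theorem}[\cite{HHM}]\label{thm:HHM}
For $k\ge3$ and $c>0$ there is $\eps>0$ such that, for large $n\in k\mathbb N$, an $n$-vertex $k$-graph $H$ with minimum degree at least $cpn^{k-1}$ has a perfect matching if it is $(p,\eps p^k,\eps)$-pseudo-random, or if it has density $p$ and $\lambda(H)<\eps p^{k/2+1}n^{k/2}$.\qed
\end{theorem}

\subsection*{Decompositions into matchings}
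Write $\chi'(H)$ for the least number of matchings which partition $E$. Pippenger and Spencer~\cite{PS} showed that $\chi'(H)=(1+o(1))d$ when $H$ has maximum degree $d$ and codegrees $o(d)$. Frieze and Krivelevich~\cite{FrK} covered almost all edges by disjoint perfect matchings under a strong notion of pseudo-randomness.

Exact results are much harder. Baranyai~\cite{Bar} proved that complete $k$-graphs with $k\mid n$ have $1$-factorisations, and dense extensions are due to Keevash~\cite{Kee} and to Cheng, Glock and Lane~\cite{CGL}. Chatterjee, Ferber, Sales and Shurman~\cite{CFSS} determined the chromatic index of almost all $3$-graphs. A design with a $1$-factorisation is called \emph{resolvable}. Resolvable Steiner triple systems exist for all $n\equiv3\pmod6$~\cite{RW}, while others have no perfect matching at all~\cite{BH}. Ferber and Kwan~\cite{FK} conjectured that almost all of these systems are resolvable, and Bowtell and Montgomery~\cite{BM} proved the analogous statement for Latin squares. Resolutions of random designs and of regular hypergraphs are also the subject of two very recent preprints~\cite{P1,P2}. We have not compared our hypotheses with theirs in detail, and we claim no priority for statements about random designs.

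\subsection*{Main results}
A $k$-graph with a $1$-factorisation must be regular. For regular $k$-graphs we obtain one from much less pseudo-randomness than Theorem~\ref{thm:HHM} requires for one matching.

\begin{theorem}\label{thm:eig}
For $k\ge2$ and $\gamma>0$ there are $\eps>0$ and $n_0$ such that every regular $k$-graph $H$ on $n>n_0$ vertices with density $p>0$ and $\lambda(H)\le\eps p^{1+\gamma}n^{k/2}$ satisfies
\begin{equation}\label{eq:chi}
\chi'(H)=\big\lceil |E|/\lfloor n/k\rfloor\big\rceil.
\end{equation}
In particular, $H$ has a $1$-factorisation if $k\mid n$.
\end{theorem}

The exponent of $p$ is essentially optimal. Take $k$ disjoint copies of a $k$-graph which satisfies the hypothesis and whose order is not divisible by $k$. The result has $\lambda=O(pn^{k/2})$ and no perfect matching. In the setting of~\cite{HHM} we can replace $\alpha=\eps p^k$ by $\alpha=\eps p$.

\begin{theorem}\label{thm:pseudo}
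For $k\ge2$ there are $\eps,C>0$ and $n_0$ such that \eqref{eq:chi} holds for every regular $(p,\eps p,\eps)$-pseudo-random $k$-graph on $n>n_0$ vertices with $p\ge(\log n)^C/n$.
\end{theorem}

The lower bound on $p$ is automatic under the pseudo-randomness assumed in Theorem~\ref{thm:HHM}, by \cite[Lemma~1.9]{HHM}. For designs, control of sets of linear size is enough. Say that $H$ is \emph{$\eps$-uniform} if, with $p=p(H)$,
\[
\big|e(A_1,\dots,A_k)-p|A_1|\cdots|A_k|\big|\le\eps pn^k\qquad\text{for all }A_1,\dots,A_k\subseteq V.
\]

\begin{theorem}\label{thm:design}
For $k\ge3$ there are $\eps>0$ and $n_0$ such that \eqref{eq:chi} holds for every $\eps$-uniform $k$-graph on $n>n_0$ vertices in which all pairs have the same positive codegree. In particular, every $\eps$-uniform Steiner system $S(t,k,n)$ with $t\ge2$, $k\mid n$ and $n>n_0$ is resolvable.
\end{theorem}

Almost all Steiner triple systems are $o(1)$-uniform: the upper bound is proved in~\cite{FK}, and the lower bound follows by taking complements. So Theorem~\ref{thm:design} contains the conjecture of Ferber and Kwan.

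All three theorems are instances of one result. Let $H$ have maximum degree $d\ge1$, and define a symmetric stochastic matrix $P$ by
\[
P(u,v)=\frac{|\{e\in E:u,v\in e\}|}{(k-1)d}\quad(u\ne v),\qquad P(v,v)=1-\frac{\deg(v)}d.
\]
This is the random walk on $H$. We write $P(v,A)=\sum_{u\in A}P(v,u)$.

\begin{definition}
The $k$-graph $H$ is \emph{$(\eps,j,\xi)$-mixing} if
\begin{itemize}
\item[(M1)] $H$ is $\eps$-uniform;
\item[(M2)] all entries of $P$ are at most $\xi$;
\item[(M3)] $P^j(v,A)\le|A|/n+\eps$ for all $v\in V$ and $A\subseteq V$.
\end{itemize}
\end{definition}

Condition (M2) says that $H$ is nearly regular with small codegrees. Let $q(H)$ be the least $q$ for which there are sets $V_1,\dots,V_q\subseteq V$, of sizes divisible by $k$, such that each vertex $v$ lies in exactly $\deg(v)$ of them. This number depends only on the degree sequence, and the vertex sets of the colour classes show that $\chi'(H)\ge q(H)$.

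\begin{theorem}\label{thm:main}
For $k\ge2$ and $j\ge1$ there are $\eps,C>0$ and $n_0$ such that every $(\eps,j,(\log n)^{-C})$-mixing $k$-graph $H$ on $n>n_0$ vertices satisfies $\chi'(H)=q(H)$.
\end{theorem}

The theorem reaches every polynomial degree. For example, by the scalar and matrix Chernoff bounds it applies to binomial random $k$-graphs of expected degree at least $n^\gamma$, for any fixed $\gamma>0$. It does not reach degrees $n^{o(1)}$, because of (M3). We also leave open whether Theorem~\ref{thm:eig} holds with $\gamma=0$, and whether there are analogous decompositions into loose Hamilton cycles.

\subsection{Proof overview and organisation}
We use absorption. As in~\cite{BM}, a sparse set of edges is coloured in advance in such a way that the colours it occupies at chosen vertices can later be switched. In~\cite{BM} each switch is performed by a configuration of bounded size. In our setting these may not exist: in a random $k$-graph of degree $n^\gamma$ with $\gamma<k/2-1$, every non-empty set of boundedly many edges covers some vertex exactly once.

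We therefore use large \emph{gadgets}, each of which performs many switches. Consider all sets of vertex--colour pairs which can be occupied by a proper colouring of a fixed uniform $k$-graph. By an extremal choice, a constant proportion of them remain feasible when the colour changes on all vertices of one edge. Uniformity and the Fourier transform convert this into the same statement for a switch at just two vertices (Lemma~\ref{lem:gadget}). Fourier analysis has been used on exact covering problems, in a different way, in~\cite{KLP,EMM}.

A gadget only accepts a constant proportion of switches, and which ones it accepts changes after each use. We join each required switch to many gadgets by random hypergraph Kempe chains. By (M3), each attempt succeeds with constant probability, whatever the states of the gadgets. Since $w$ switches can lead to only $n^{O(w)}$ states, a union bound shows that all demands can be met (Lemma~\ref{lem:absorb}).

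Section~\ref{sec:partial} deals with almost complete colourings and Section~\ref{sec:absorb} with the absorbing structure. The theorems are proved in Section~\ref{sec:proof}.

\subsection*{Notation and properties of mixing hypergraphs}
Until the end of the proof of Theorem~\ref{thm:main}, $H$ is $(\eps,j,\xi)$-mixing with $\xi=(\log n)^{-C}$, maximum degree $d$ and density $p$, where $1/n\ll\eps,1/C\ll1/k,1/j$. Since (M3) persists when $j$ increases, we assume that $j$ is odd. Put $L=\lceil\log n\rceil$. Implicit constants depend only on $k$ and $j$. Both $\xi$ and $1/d\le k\xi$ are negligible compared with every power of $L$ that occurs below. Also $pn^{k-1}=(1-o(1))(k-1)!\,d$.

A set $A\subseteq V$ is \emph{$\sigma$-thin} if $P(v,A)\le\sigma$ for all $v$. Then $|A|\le\sigma n$, and $P^i(v,A)\le\sigma$ for all $i\ge1$. We write \emph{w.o.p.}\ for ``with probability $1-n^{-\omega(1)}$''. Besides the inequalities of Chernoff and McDiarmid we use the following, which holds because $\mathbb E\exp(\sum X_i/b)\le\exp(2\mu/b)$.

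\begin{fact}\label{fact}
Let $X_1,X_2,\ldots\in[0,b]$ be revealed in turn. If their conditional expectations always sum to at most $\mu$, then w.o.p.\ $\sum X_i\le2\mu+bL^2$.\qed
\end{fact}

Uniformity passes to sparse random vertex sets. The proof follows the sampling and transference arguments of~\cite{AFKK,CG}.

\begin{lemma}\label{lem:sample}
Let $U$ contain each vertex independently with probability $\tau\ge L^{-50}$. Then w.o.p.
\begin{itemize}
\item[(a)] $|U|=(1+o(1))\tau n$ and $U$ is $2\tau$-thin;
\item[(b)] $e(\{v\},V,\dots,V,U,\dots,U)=(1+o(1))\tau^ipn^{k-1}$ for all $v$ and $i$, where $U$ occurs $i$ times;
\item[(c)] for $A_2,\dots,A_k\subseteq U$, the quantity $|e(A_1,\dots,A_k)-p\prod|A_i||$ is at most $2\eps p\tau^{k-1}n^k$ if $A_1\subseteq V$, and at most $2\eps p\tau^kn^k$ if $A_1\subseteq U$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from McDiarmid's inequality and (M2). For (c), put $\nu=\one_U/\tau$ and
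\[
T(f_1,\dots,f_k)=\frac1{pn^k}\sum_{x\in V^k}\big(\one_{\{x_1,\dots,x_k\}\in E}-p\big)f_1(x_1)\cdots f_k(x_k).
\]
Let $0\le f_1\le\nu$, let each other $f_i$ satisfy $0\le f_i\le\nu$ or $0\le f_i\le1$, and let $s=\pm1$. We show that w.o.p., for all such choices, there is a set $A$ with
\begin{equation}\label{eq:replace}
sT(f_1,f_2,\dots,f_k)\le sT(\one_A,f_2,\dots,f_k)+o(1).
\end{equation}
As $T$ is symmetric, at most $k$ applications of this reduce (c) to (M1).

Define $\varphi$ by $sT(f,f_2,\dots,f_k)=\avg_x f(x)\varphi(x)$ for all $f$. By (a) and (b), $|\varphi|\le2$. Let $\zeta=\tau L^{-3}$. For $i\ge2$, put each $x$ in $S_i$ independently with probability $\zeta f_i(x)$, and define $\tilde\varphi$ as $\varphi$ with $\one_{S_i}/\zeta$ in place of $f_i$. Then $\tilde\varphi(x)$ has mean $\varphi(x)$. Its variance is $O(\xi\zeta^{-2k})$, because an edge at $x$ shares a second vertex with only $O(\xi d)$ others at $x$. Hence there is a choice with all $|S_i|\le4k\zeta n$ and $\avg|\varphi-\tilde\varphi|\le\xi^{1/3}$. Let $\psi$ be $\tilde\varphi$ truncated to $[0,2]$, so that $\avg|\varphi_+-\psi|\le\xi^{1/3}$.

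The function $\psi$ is determined by $s,S_2,\dots,S_k$. So it lies in a family of $\exp(O(\tau n/L^2))$ functions which does not depend on $U$. By Chernoff's inequality, each of them satisfies $\avg\nu\psi\le\avg\psi+L^{-1/2}$ with probability $1-\exp(-\Omega(\tau n/L))$, so w.o.p.\ all do. Then
\[
\avg f_1\varphi\le\avg\nu\varphi_+\le\avg\nu\psi+\xi^{1/3}/\tau\le\avg\varphi_++o(1),
\]
which is \eqref{eq:replace} with $A=\{\varphi>0\}$.
\end{proof}

\section{Partial colourings of mixing hypergraphs}\label{sec:partial}

\subsection{Colourings as tilings}
Let $q=q(H)\ge d$ and call the elements of $[q]$ \emph{colours}. A \emph{cell} is a pair $(v,c)\in V\times[q]$, and the set of \emph{items} is $I=E\cup(V\times[q])$. The items \emph{at} a vertex $v$ are the cells $(v,c)$ and the edges containing $v$. Giving the edge $e$ the colour $c$ is represented by the \emph{block}
\[
B(e,c)=\{e\}\cup(e\times\{c\}).
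\]
We identify sets of items with their indicator vectors. A vector is \emph{tileable} if it is a sum of blocks. A set is thus tileable exactly when it is a disjoint union of blocks, and a tileable set containing $E$ gives a proper edge colouring of $H$.

A vector $y\in\mathbb R^I$ is \emph{consistent} if $\sum_cy(v,c)=\sum_{e\ni v}y(e)$ for all $v$. It is \emph{balanced} if moreover it is integral and $k$ divides $\sum_vy(v,c)$ for all $c$. Balanced vectors form a group containing all blocks.

A set $Z\subseteq I$ is \emph{$\sigma$-thin} if it has at most $\sigma d$ items at each vertex and $\{v:(v,c)\in Z\}$ is $\sigma$-thin for each $c$. In this case
\begin{equation}\label{eq:thin}
\text{for every item $x$, at most $k\sigma d$ blocks contain $x$ and an item of $Z\setminus\{x\}$.}
\end{equation}
We first decide which cells will stay empty.

\begin{lemma}\label{lem:empty}
We have $q=(1+O(\xi))d$, and there is a $\sqrt\xi$-thin set $Z_0$ of cells such that $I\setminus Z_0$ is balanced.
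\end{lemma}

\begin{proof}
Let $d\le r\le\lceil(1+\xi)d\rceil$ and $m=\sum_v(r-\deg v)$. We look for sets $Y_1,\dots,Y_r\subseteq V$ with $|Y_c|\equiv n\pmod k$, such that each $v$ lies in exactly $r-\deg v=O(\xi d)$ of them. Their complements are sets as in the definition of $q(H)$.

Suppose first that $m\ge L^2r$. Let each vertex independently join $r-\deg v$ of the sets, chosen uniformly. W.o.p.\ each $Y_c$ is $O(\xi L^2)$-thin and $|Y_c\setminus Y_{c+1}|\ge k$. For $c=1,\dots,r-1$, move fewer than $k$ vertices of $Y_c\setminus Y_{c+1}$ to $Y_{c+1}$ so that $|Y_c|\equiv n$. The last congruence follows from $\sum_c(n-|Y_c|)=k|E|$.

This case includes $r=\lceil(1+\xi)d\rceil$, which gives the bound on $q$. Now let $r=q$. If $m<L^2q$, take sets $Y_c$ given by the definition of $q$. As long as $|Y_c|\ge|Y_{c'}|+2k$ for some $c,c'$, move $k$ vertices of $Y_c\setminus Y_{c'}$ to $Y_{c'}$. In the end all sets have size at most $L^2+k$, so they are $O(\xi L^2)$-thin by (M2). In either case put $Z_0=\{(v,c):v\in Y_c\}$.
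\end{proof}

\subsection{Almost complete tilings}
We use the following case of a theorem of Ehard, Glock and Joos.

\begin{theorem}[{\cite[Theorem 1.2]{EGJ}}]\label{thm:EGJ}
Let $r\ge2$, let $\delta=1/(100r^2)$ and let $\Delta$ be large. Let $G$ be an $r$-graph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$ and at most $\exp(\Delta^{\delta^2})$ edges. Given at most $\exp(\Delta^{\delta^2})$ functions $\omega:E(G)\to\mathbb R_{\ge0}$ with $\omega(E(G))\ge\Delta^{3/2}\max\omega$, there is a matching $M$ with $\omega(M)=(1\pm\Delta^{-\delta})\omega(E(G))/\Delta$ for each of them.\qed
\end{theorem}

After removing the absorbing structure we need a leftover much thinner than that structure. So we first restore regularity by a fractional tiling, in the spirit of the boosting in~\cite{GKLO}.

\begin{lemma}\label{lem:almost}
Let $Z\subseteq I$ be $L^{-1}$-thin and let $I\setminus Z$ be consistent. Then $I\setminus Z$ is the disjoint union of a tileable set and an $L^{-30k-1}$-thin set.
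\end{lemma}

\begin{proof}
All norms in this proof are $\ell^\infty$ norms or the corresponding operator norms. Let $J$ be the matrix with all entries $1/n$, and put $Q=P-J$. Then $\|Q\|\le2$, and $\|Q^j\|\le2\eps$ by (M3). So $\sum_i(-(k-1)Q)^i$ converges, and
\[
\mathrm{Id}+(k-1)P=(\mathrm{Id}+(k-1)J)(\mathrm{Id}+(k-1)Q)
\]
has an inverse of norm $O(1)$. The same is true of the matrix $N(u,v)=|\{e\in E:u,v\in e\}|/d$, which differs from it by $O(\xi)$ in norm.

For a weighting $x$ of the blocks let $\partial x=\sum_Bx(B)B\in\mathbb R^I$. Given a consistent $y$, put
\[
y_c(v)=y(v,c)-\frac1q\sum_{e\ni v}y(e),\qquad
(\Psi y)(B(e,c))=\frac{y(e)}q+\frac1d\sum_{v\in e}(N^{-1}y_c)(v).
\]
Consistency gives $\sum_cy_c=0$. Hence $\partial\Psi y=y$, and clearly $\|\Psi y\|=O(\|y\|/d)$.

Let $\Pi$ set to zero the weights of all blocks meeting $Z$. If $y$ is consistent and vanishes on $Z$, then so is and does $y-\partial\Pi\Psi y$, and by \eqref{eq:thin} its norm is $O(\|y\|/L)$. Let $x_0$ give weight $1/d$ to each block avoiding $Z$. The error $y=\one_{I\setminus Z}-\partial x_0$ is consistent, vanishes on $Z$ and has norm $O(1/L)$. Add $\Pi\Psi y$ to the weighting and repeat with the new error. In the limit we obtain weights $x(B)=(1+o(1))/d$ on the blocks avoiding $Z$, with $\partial x=\one_{I\setminus Z}$.

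Let $\Delta_0$ be a large power of $L$, the exponent depending on $k$. Keep each block independently with probability $\Delta_0x(B)$. W.o.p.\ the resulting $(k+1)$-graph on $I\setminus Z$ has degrees $\Delta_0\pm\Delta_0^{2/3}$ and codegrees at most $2L^2$. Thinness is defined by polynomially many inequalities $w(\cdot)\le\sigma$, where $w$ is a non-negative weighting of items with values $O(\xi)$ and total $O(1)$. We may ignore those with $w(I\setminus Z)\le L^{-30k-1}$. For the others, the functions $\omega(B)=w(B)$ satisfy the hypothesis of Theorem~\ref{thm:EGJ} with $\Delta=\Delta_0+\Delta_0^{2/3}$. The matching it provides leaves weight $O(\Delta^{-\delta})\le L^{-30k-1}$ uncovered for each $w$.
\end{proof}

\section{Gadgets and the absorbing structure}\label{sec:absorb}

For a vertex $u$ and colours $a\ne b$, the \emph{arc} $[u,a,b]$ is the vector with entry $-1$ at $(u,a)$, entry $1$ at $(u,b)$ and no other non-zero entries. It is \emph{carried} by $u$, its \emph{source} is $(u,a)$ and its \emph{type} is $(a,b)$.

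\subsection{Gadgets}

\begin{lemma}\label{lem:gadget}
There is $\eta=\eta(k)>0$ such that the following holds for large $N$. Let $G$ be an $\eta$-uniform $k$-graph on $N$ vertices with degrees at most $\Delta$ and at least $\Delta N/(4k)$ edges. Fix $4k\Delta$ colours, among them $a$ and $b$. Then there are $F\subseteq E(G)$ and a non-empty family $\cF$ of sets of cells in these colours such that, for every $T\in\cF$,
\begin{itemize}
\item[(i)] $F\cup T$ is tileable;
\item[(ii)] $T+[x,a,b]+[y,b,a]\in\cF$ for at least $\eta N^2$ ordered pairs $(x,y)$ of distinct vertices.
\end{itemize}
\end{lemma}

We call $(F,\cF)$ a \emph{gadget for $\{a,b\}$}, and the members of $\cF$ its \emph{states}.

\begin{proof}
For $F\subseteq E(G)$, a \emph{pattern} of $F$ is a set $T$ of cells in the given colours such that $F\cup T$ is tileable. Let $f(F)$ be the number of patterns. Greedy colouring gives $f(F)\ge1$. With $m=|E(G)|$ and $D=2^{16k^2}$ we have $f(E(G))\le2^{4k\Delta N}\le D^m$.

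Choose $F$ minimising $f(F)D^{-2|F|}$. Comparison with $E(G)$ gives $|F|\ge m/2$. Comparison with $F\setminus\{e\}$ gives $f(F\setminus\{e\})\ge f(F)/D^2$ for all $e\in F$.

For an integer vector $y$ indexed by cells, let $g(y)$ be the proportion of patterns $T$ of $F$ for which $T+y$ is also a pattern of $F$. Write $t_v=[v,a,b]$, and let $e\in F$. A pattern $T'$ of $F\setminus\{e\}$ uses at most a quarter of the colours at the vertices of $e$. By symmetry between the colours, at least half of these patterns use neither $a$ nor $b$ there. For such $T'$, both $T'\cup(e\times\{a\})$ and $T'\cup(e\times\{b\})$ are patterns of $F$. Thus $g(\sum_{v\in e}t_v)\ge1/(2D^2)$ for $e\in F$. As $g\ge0$,
\begin{equation}\label{eq:edge}
\avg_{e\in E(G)}g\Big(\sum_{v\in e}t_v\Big)\ge\frac1{4D^2}.
\end{equation}

By Parseval's identity $g(y)=\int\chi(y)\,d\mu(\chi)$, where $\mu$ is a probability measure on the characters of the lattice of such vectors. (Its density is proportional to the squared modulus of the Fourier transform of the set of patterns.) Fix $\chi$ and put $z_v=\chi(t_v)$. By multilinearity, uniformity extends from sets to $[0,1]$-valued functions. The function $z$ is a combination of four of these with coefficients $\pm1,\pm\mathrm i$. Therefore
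\[
\Big|\avg_{e\in E(G)}\prod_{v\in e}z_v\Big|\le\big|\avg_vz_v\big|^k+4^k\eta\le\big|\avg_vz_v\big|^2+4^k\eta.
\]
Take $\eta=4^{-k}/(8D^2)$. Integrating and using \eqref{eq:edge}, we get
\[
\avg_{x,y}g(t_x-t_y)=\int\big|\avg_vz_v\big|^2d\mu\ge\frac1{8D^2}.
\]
Join two patterns of $F$ if they differ by $t_x-t_y$ for some $x\ne y$. The pairs with $x=y$ contribute only $1/N$ above, so this graph has average degree at least $N^2/(9D^2)$. Let $\cF$ be the vertex set of a subgraph with minimum degree at least $N^2/(18D^2)\ge\eta N^2$.
\end{proof}

\subsection{The absorbing structure}
From now on let
\[
K=L^{34},\qquad\pi=L^{-50},\qquad\theta=L^{-55},\qquad h=(k-1)^{j+2}.
\]

\begin{lemma}\label{lem:absorb}
Let $Z\subseteq I$ be $L^{-20}$-thin and let $S\subseteq Z$ be a set of cells. Let $\Gamma$ be a graph on $[q]$ with degrees at most $K$. Let $\cA$ be a set of arcs with sources in $S$ such that
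\begin{itemize}
\item[(A1)] each vertex carries at most $L^{-20}d$ arcs;
\item[(A2)] for all $a,b$, the set of vertices carrying an arc of type $(a,b)$ is $\theta$-thin;
\item[(A3)] if $[u,a,b]\in\cA$, then $ab\in\Gamma$ and $[u,b,a]\notin\cA$.
\end{itemize}
Then there is a tileable $L^{-10}$-thin set $\Sigma$ with $\Sigma\cap Z=S$ and the following property. Suppose that the arcs in $\cA'\subseteq\cA$ have distinct sources and that, for all $a,b$, the numbers of arcs of types $(a,b)$ and $(b,a)$ in $\cA'$ are congruent modulo $k$. Then $\Sigma+\sum_{\alpha\in\cA'}\alpha$ is tileable.
\end{lemma}

\begin{proof}
We build $\Sigma$ from disjoint blocks by a random process. Initially the \emph{sources} are the cells of $S$. An item is \emph{used} if it lies in $Z$ or in the current $\Sigma$, or is a source. We abort if the set of used items ceases to be $L^{-10}$-thin.

\medskip\noindent\emph{Step 1: helpers and root edges.}
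For each ordered pair $(a,b)$ with $ab\in\Gamma$, do the following $\lceil\theta n\rceil$ times. Choose uniformly an edge $f$ such that $f$ and all cells of $f\times\{a,b\}$ are unused. Add $B(f,a)$ to $\Sigma$, make the cells of $f\times\{b\}$ sources, and add the arcs $[v,b,a]$, $v\in f$, to $\cA$. We call $f$ an \emph{$(a,b)$-helper}.

Almost all edges are eligible, so a given vertex lies in $f$ with probability $O(1/n)$. Since $K\theta=L^{-21}$, Fact~\ref{fact} shows that w.o.p.\ the used set stays $O(L^{-20})$-thin and that (A1) and (A2) survive up to constant factors. Property (A3) survives as well.

For $ab\in\Gamma$, let $\cA_{ab}$ be the set of arcs of type $(a,b)$ or $(b,a)$. We now give each source a \emph{root edge}, and write $e(\alpha)$ for the root edge of the source of $\alpha$. Let $W_{ab}$ consist of the vertices carrying arcs of $\cA_{ab}$ and the vertices of those edges $e(\alpha)$, $\alpha\in\cA_{ab}$, which have been chosen so far. We also abort if some $W_{ab}$ ceases to be $L\theta$-thin. For each source $(u,a)$ in turn, choose uniformly an edge $e\ni u$ such that $(u,a)$ is the only used item of $B(e,a)$ and $e\setminus\{u\}$ avoids $\bigcup_bW_{ab}$. Make $e$ the root edge of $(u,a)$ and add $B(e,a)$ to $\Sigma$.

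By \eqref{eq:thin} and $KL\theta=o(1)$, there are $(1-o(1))d$ choices. So a vertex $x\ne u$ lies in $e$ with probability $O(P(u,x))$. As $P$ is doubly stochastic, Fact~\ref{fact} gives that w.o.p.\ we do not abort, the used set stays $O(L^{-20})$-thin, and
\begin{equation}\label{eq:roots}
\text{each $W_{ab}$ is $O(\theta)$-thin, and each vertex lies in $e(\alpha)$ for $O(L^{-20}d)$ arcs $\alpha$.}
\end{equation}
By construction and (A3), the edges $e(\alpha)$, $\alpha\in\cA_{ab}$, are pairwise disjoint. Fix such an outcome.

\medskip\noindent\emph{Step 2: modules.}
For each $ab\in\Gamma$ we build $2L^3$ \emph{modules}, divided into $2L$ \emph{groups} of $L^2$. The modules are built one after another, each as follows.

First choose a \emph{palette} of $8kL^2$ colours. It consists of $a$, $b$, a uniformly random further colour $c$, and uniformly random other colours. Call an edge \emph{spoiled} if it is used or if one of its vertices has a used cell in a palette colour. The proportion of spoiled edges is $O(L^{-8})$.

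Next choose disjoint sets $U_1,\dots,U_{2h}$, with union $U$, by letting each vertex independently join each of them with probability $\pi$. We condition on two events: that $U$ and all $U_i$ satisfy the conclusions of Lemma~\ref{lem:sample}, and that each $U_i$ spans at most $\pi^k|E|/L$ spoiled edges. By Markov's inequality they hold together with probability at least $1/2$.

Keep each unspoiled edge inside $U_i$ with probability $L^2/(\pi^{k-1}d)$. By Chernoff's inequality and a union bound over the $2^{k|U_i|}$ tuples of subsets, some outcome is a $3\eps$-uniform $k$-graph on $U_i$ with degrees at most $2L^2$ and $(1+o(1))L^2|U_i|/k$ edges. Apply Lemma~\ref{lem:gadget} to it and the palette. This gives a gadget $(F_i,\cF_i)$, which we take for $\{a,c\}$ if $i\le h$ and for $\{b,c\}$ if $i>h$. Choose an initial state $T_i^0\in\cF_i$ and add $F_i\cup T_i^0$ to $\Sigma$.

We now connect the arcs to the gadgets. Given an edge $e$ and $u\in e$, a \emph{tree on $(e,u)$} is grown as follows. The edge $e$ has level $0$, and its \emph{children} are the vertices of $e\setminus\{u\}$. For $i=1,\dots,j+1$ and each child $x$ of an edge of level $i-1$, choose independently and uniformly an ordered edge with first vertex $x$. It has level $i$ and its other vertices are its children. At level $j+1$ the choice is restricted to edges whose children all lie in $U$. These last children are the \emph{leaves} $x_1,\dots,x_h$, listed in a fixed order.

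To \emph{colour the tree by $(c_1,c_2)$} means to give the even levels the colour $c_1$ and the odd levels the colour $c_2$. As $j+1$ is even, interchanging the two colours changes the sum of the blocks of the tree by
\begin{equation}\label{eq:tree}
[u,c_1,c_2]+\sum_{i=1}^h[x_i,c_1,c_2].
\end{equation}

The \emph{wire} of an arc $\alpha=[u,a,b]$ consists of a tree on $(e(\alpha),u)$ coloured by $(a,c)$ and a tree on $(e',u)$ coloured by $(c,b)$, where $e'$ is a uniformly random edge at $u$. For arcs of type $(b,a)$, exchange $a$ and $b$. Choose wires for all arcs of $\cA_{ab}$, independently given $U$. The \emph{new blocks} of a wire are its blocks other than that of $e(\alpha)$, which is already in $\Sigma$. A wire is \emph{faulty} if
\begin{itemize}
\item[(F1)] a new block contains an item used before this module; or
\item[(F2)] two of its children coincide, or one of them is $u$; or
\item[(F3)] one of its vertices other than a leaf lies in $U$; or
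\item[(F4)] it shares a vertex with another wire of this module.
\end{itemize}
A wire which is not faulty can meet the sets $F_i\cup T_i^0$ only in the cells at its leaves. If it does not meet them, we \emph{install} it by adding its new blocks to $\Sigma$. This completes the module. Note that $\Sigma$ is tileable and $\Sigma\cap Z=S$.

\begin{claim}\label{cl:abort}
W.o.p.\ the used set stays $O(L^{-11})$-thin, so the process is not aborted.
\end{claim}

\begin{proof}
There are at most $qKL^3$ modules, so w.o.p.\ each colour lies in $O(KL^5)$ palettes. Consider a module for $ab$. Its gadgets and leaves lie in the $O(\pi)$-thin set $U$. The other vertices of its wires are reached from $W_{ab}$ by at most $j+1$ random steps, each dominated by $(1+o(1))P$. By \eqref{eq:roots} and Fact~\ref{fact}, they w.o.p.\ form an $O(\theta)$-thin set. So the cells added in any one colour form an $O(KL^5\pi)=O(L^{-11})$-thin set.

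Now fix a vertex $v$. It lies in the set $U$ of a module with conditional probability $O(\pi)$, and then receives $O(L^2)$ items. W.o.p.\ this contributes $O(qKL^5\pi)=O(L^{-11}d)$ items in total. By \eqref{eq:roots}, each vertex lies in the root edge of $O(L^{-17}d)$ wires. Since $P$ is doubly stochastic, w.o.p.\ $v$ is a non-leaf vertex of only $O(L^{-17}d)$ wires.
\end{proof}

\begin{claim}\label{cl:faulty}
Given everything before a module, each wire in it is faulty with probability $o(1)$.
\end{claim}

\begin{proof}
Given the palette and the earlier levels, a random edge of the wire equals any particular edge with probability $O(1/d)$. At level $j+1$ this follows by averaging over $U$: the children of that edge lie in $U$ with probability $O(\pi^{k-1})$, and by Lemma~\ref{lem:sample}(b) there are $\Omega(\pi^{k-1}d)$ choices.

The new blocks contain the cells $e(\alpha)\times\{c\}$. These are unused with probability $1-o(1)$, because $c$ is random. Their other items are random edges and cells at children of random edges. By thinness, (F1) therefore has probability $o(1)$. Event (F2) has probability $O(\xi\pi^{-k})$, and (F3) has probability $O(\pi)$.

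For (F4), recall that the root edges are disjoint. A child of a random edge of our wire lies in $W_{ab}$ with probability $O(\theta)$. Now fix $U$ and a vertex $x$. By \eqref{eq:roots}, the expected number of times that $x$ is a child of a random edge of level at most $j$, over all wires of the module, is $O(\theta)$. In particular each vertex starts $O(\theta)$ edges of level $j+1$ in expectation. By Lemma~\ref{lem:sample}(b), the expected number of times that $x$ is a leaf is then
\[
O(\theta)\cdot\frac{e(\{x\},V,U,\dots,U)}{\pi^{k-1}d}=O(\theta/\pi)=o(1).
\]
Since the wires are independent given $U$, event (F4) has probability $o(1)$.
\end{proof}

\medskip\noindent\emph{Step 3: serving a couple.}
A \emph{couple} is a pair of arcs $[u,a,b],[v,b,a]\in\cA$. Consider their wires in a module for $ab$. Let $x_i$ and $x_{h+i}$, for $i\le h$, be the leaves of the trees of the first wire coloured by $(a,c)$ and $(c,b)$ respectively. Let $y_i$ and $y_{h+i}$ be the leaves of the trees of the second wire coloured by $(c,a)$ and $(b,c)$ respectively. Put
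\[
m_i=[x_i,c,a]+[y_i,a,c]\quad(i\le h),\qquad m_i=[x_i,b,c]+[y_i,c,b]\quad(i>h).
\]
Suppose that the gadgets are in states $T_i\in\cF_i$. The couple \emph{fits} if, for every $i$, we have $x_i\ne y_i$ and $T_i+m_i\in\cF_i$, and $T_i$ agrees with $T_i^0$ at $x_i$ and $y_i$.

The cells which the wires occupy at $x_i$ and $y_i$ are the two cells added by $m_i$. If the couple fits, they are not in $T_i^0$. So if moreover neither wire is faulty, then both are installed. We can then \emph{serve} the couple: interchange the colours in all four trees and replace each $T_i$ by $T_i+m_i$. By \eqref{eq:tree}, this changes the sum of all blocks by exactly $[u,a,b]+[v,b,a]$.

\begin{claim}\label{cl:fit}
There is $\kappa=\kappa(k,j)>0$ with the following property. Fix the palette, the sets $U_i$ and the gadgets of a module, and states $T_i$ which differ from $T_i^0$ at $O(\theta n)$ vertices. Then a given couple fits with probability at least $\kappa$ over the choice of its wires.
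\end{claim}

\begin{proof}
We first show that, for any sets $X_1,\dots,X_h\subseteq U$ of size at least $\eta\pi n/5$, a tree on any $(e,u)$ has its $i$th leaf in $X_i$ for all $i$ with probability $\Omega(1)$. Consider an edge of level $j+1$, whose children should lie in $X_1,\dots,X_{k-1}$, say. Call $w$ \emph{bad} for it if $e(\{w\},X_1,\dots,X_{k-1})<\frac12p\prod_{i<k}|X_i|$. By Lemma~\ref{lem:sample}(c), at most $4\eps(10h/\eta)^{k-1}n$ vertices are bad. The first vertex of our edge is reached from a vertex of $e$ by $j$ random steps. By (M3) and the choice of $\eps$, it is bad with probability at most $1/(2h)$. So with probability at least $1/2$, no edge of level $j+1$ starts at a vertex which is bad for it. These edges then independently hit their targets with probability at least $\frac13(\eta/10h)^{k-1}$ each, by Lemma~\ref{lem:sample}(b).

Since $\theta=o(\pi)$, Lemma~\ref{lem:gadget}(ii) gives at least $\eta|U_i|^2/2$ acceptable pairs $(x_i,y_i)$ for each $i$. So at least $\eta|U_i|/4$ vertices $x_i$ have at least $\eta|U_i|/4$ acceptable partners each. Apply the first paragraph to the two trees of the first wire with these sets of vertices $x_i$. Then apply it to the two trees of the second wire with the sets of partners.
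\end{proof}

\medskip\noindent\emph{Step 4: serving all couples.}
A \emph{demand} for $ab\in\Gamma$ is a list of pairwise disjoint couples from $\cA_{ab}$. Its length is $O(\theta n)$.

\begin{claim}\label{cl:half}
W.o.p.\ every group of modules for $ab$, starting from its initial states, can serve at least half of the couples of every demand for $ab$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:faulty}, an arc has more than $\kappa L^2/8$ faulty wires in a group with probability at most $2^{L^2}o(1)^{\kappa L^2/8}$. So w.o.p.\ this never happens.

Fix a group. A \emph{record} is a demand, of length $w$ say, together with an assignment of fewer than half of its couples to modules of the group. There are at most $n^{3w}$ records of length $w$. Fix one, with $w'>w/2$ unassigned couples. In each module, expose the wires of the couples assigned to it first. Adding their vectors $m_i$ to the initial states defines the \emph{final states} of the module. If the results are not states, use the initial states instead. Now expose the wires of the unassigned couples. By Claim~\ref{cl:fit}, the number of pairs of an unassigned couple and a module whose final states it fits dominates $\mathrm{Bin}(w'L^2,\kappa)$. It is therefore at least $\kappa w'L^2/2$ with probability at least $1-\exp(-\kappa wL^2/16)$. By a union bound, w.o.p.\ this holds for all groups and all records.

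Given a demand, serve its couples greedily in the modules of the group until this is no longer possible. If fewer than half were served, we have a record whose final states are the current states. At most $\kappa w'L^2/4$ of its fitting pairs involve a faulty wire. So another couple can be served, a contradiction.
\end{proof}

Fix an outcome satisfying Claims~\ref{cl:abort} and~\ref{cl:half}, and let $\cA'$ be as in the lemma. Suppose that $\cA'$ has $kt$ more arcs of type $(a,b)$ than of type $(b,a)$, so that $t\le\theta n$. Recolour $t$ of the $(a,b)$-helpers from $a$ to $b$, and add their $kt$ arcs to $\cA'$. These two changes cancel. After doing this for all pairs, the arcs of $\cA'$ still have distinct sources, and they can be arranged into one demand for each $ab\in\Gamma$. By Claim~\ref{cl:half}, the $2L>\log_2n$ groups for $ab$, used in turn, serve this demand completely. No root edge is needed twice, because the sources are distinct. The resulting blocks sum to the required vector.
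\end{proof}

\section{Proofs of the theorems}\label{sec:proof}

We set aside random spare items with which the leftover of Lemma~\ref{lem:almost} can be covered. Using them creates an imbalance among the cells, and we provide in advance a sparse system of arcs which can correct any such imbalance. This system plays the role of the absorption schematic in~\cite{BM}. At each vertex it is a Bene\v s network~\cite{Ben}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Z_0$ from Lemma~\ref{lem:empty}. It suffices to show that $I\setminus Z_0$ is tileable. Let $\rho=L^{-30}$, and choose $s=O(L)$ with $L^{32}\le q/2^s<2L^{32}$.

Give each cell outside $Z_0$ at most one \emph{mark}, independently of the other cells. It is \emph{spare} with probability $\rho$, a \emph{loop cell} with probability $\rho$, and a \emph{relay of level $i$} with probability $\rho L$ for each $i=0,\dots,2s$. Make each edge \emph{spare} independently with probability $\rho$. Colour the spare edges one by one, choosing the colour $c(f)$ uniformly among those for which the cells $f\times\{c(f)\}$ are unmarked, outside $Z_0$ and not yet taken. W.o.p.\ there are always at least $q/2$ choices. Call these cells the \emph{ports} of $f$, and let $R$ be the union of the blocks $B(f,c(f))$. Finally, partition $[q]$ at random into $2^s$ \emph{fibres} of nearly equal size, indexed by $\{0,1\}^s$.

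By Fact~\ref{fact} and the inequalities of Chernoff and McDiarmid, w.o.p.\ the following hold.
\begin{itemize}
\item[(R1)] With $S$ the set of marked cells, $Z=Z_0\cup S\cup R$ is $L^{-20}$-thin, and each vertex has $O(\rho L^2d)$ marked cells.
\item[(R2)] Each item lies in at least $\rho^kd/2$ blocks whose other items are all spare.
\item[(R3)] At each vertex and in each fibre there are $O(L^2)$ spare cells and ports, and $\Theta(L^3)$ relays of each level.
\item[(R4)] For $a\ne b$, the set of $u$ such that $(u,a)$ is marked and $(u,b)$ is marked or a port is $O(\rho^2L^4)$-thin, and hence $\theta$-thin.
\item[(R5)] For any four colours, at least $\rho^4n/2$ vertices have loop cells in all of them.
\end{itemize}

Let $\Gamma$ join two colours if the indices of their fibres differ in at most one coordinate. Its degrees are $O(L^{33})\le K$. Let $\cA$ contain every arc $[u,a,b]$ with $ab\in\Gamma$ which leads from a spare cell to a relay of level $0$, from a relay to a relay of the next level, or from a relay of level $2s$ to a port. Further, for each directed cycle of length $3$ or $4$ in $\Gamma$, choose $k-1$ vertices which have loop cells in all its colours. At each of them, add to $\cA$ the arcs around the cycle, and call this set of arcs a \emph{loop}. Each colour lies on $O(K^3)$ such cycles, so by (R5) we can do this greedily without using a cell twice. The arcs of a loop sum to zero.

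By (R3), each marked cell is the source of $O(L^4)$ arcs, which with (R1) gives (A1). Property (A2) follows from (R4), and (A3) is clear. Let $\Sigma$ be given by Lemma~\ref{lem:absorb}. The sets $Z_0$, $\Sigma$ and $R$ are disjoint, and the complement of their union is balanced. By Lemma~\ref{lem:almost},
\[
I\setminus Z_0=M+Y+R+\Sigma,
\]
where $M$ is tileable and $Y$ is $(\rho^k/L)$-thin. Note that $Y$ is balanced.

\begin{claim}\label{cl:cover}
There are a set $E'$ of spare edges and a set $S'$ of spare cells such that $Y\cup E'\cup S'$ is tileable.
\end{claim}

\begin{proof}
Form a graph with one class for each $y\in Y$, consisting of the blocks given by (R2). Join two blocks if they share a spare item. By \eqref{eq:thin}, the degrees are at most $k^2\rho^kd/L$, while the classes have size at least $\rho^kd/2$. By Haxell's theorem~\cite{Hax}, an independent transversal exists whenever the classes are at least twice as large as the maximum degree. Its blocks are disjoint and cover $Y$.
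\end{proof}

Let $T'$ be the set of ports of the edges in $E'$. Then
\begin{equation}\label{eq:final}
I\setminus Z_0=M+(Y+E'+S')+(R-E'-T')+(\Sigma+T'-S'),
\end{equation}
and the first three terms are tileable. Moreover $T'-S'=(E'+T')-(Y+E'+S')+Y$ is balanced. By Lemma~\ref{lem:absorb}, the next claim shows that the last term of \eqref{eq:final} is tileable, which completes the proof.

\begin{claim}\label{cl:route}
There is $\cA'\subseteq\cA$, satisfying the conditions of Lemma~\ref{lem:absorb}, whose sum is $T'-S'$.
\end{claim}

\begin{proof}
Fix a vertex $u$. The sets $S'$ and $T'$ have equally many cells at $u$, and each has at most $z=O(L^2)$ of them in any fibre. Consider the network with nodes $(i,x)$, for $0\le i\le2s$ and $x\in\{0,1\}^s$, in which $(i-1,x)$ sends an edge to $(i,x')$ whenever $x$ and $x'$ differ in at most one coordinate. Give each node capacity $z$. Place a unit of supply at $(0,x)$ for each cell of $S'$ at $u$ in fibre $x$, and a unit of demand at $(2s,x)$ for each such cell of $T'$.

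Averaging over one coordinate at a time carries the supply to the uniform distribution on level $s$ without exceeding the capacities. The same procedure, run backwards, carries this distribution to the demand. So a feasible flow exists, and hence an integral one. Decompose it into paths. By (R3), the paths through a node $(i,x)$ can be given distinct relays of level $i$ at $u$ in fibre $x$. Each path then becomes a sequence of arcs of $\cA$ leading from a cell of $S'$ to a cell of $T'$. Doing this for all $u$ gives a set $\cA'$ with distinct sources and sum $T'-S'$.

Let $\phi(a,b)\in\mathbb Z/k\mathbb Z$ be the number of arcs of type $(a,b)$ in $\cA'$ minus the number of type $(b,a)$. Since $T'-S'$ is balanced, $\phi$ is a circulation on $\Gamma$. Every circulation on $\Gamma$ is a combination of directed cycles of length $3$ and $4$. To see this, pick one representative in each fibre. Modulo such cycles, each edge can be rerouted through the representatives of the fibres of its ends. This leaves a circulation on the hypercube formed by the representatives, and the cycle space of a hypercube is generated by its $4$-cycles.

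Write $-\phi$ as such a combination with coefficients in $\{0,\dots,k-1\}$, and add the corresponding loops to $\cA'$. The sum of $\cA'$ is unchanged, its sources are still distinct, and now $\phi=0$.
\end{proof}
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:eig}, \ref{thm:pseudo} and~\ref{thm:design}]
Let $H$ be $d$-regular, and let $r$ be the right-hand side of \eqref{eq:chi}. Clearly $\chi'(H)\ge r$. Write down a fixed ordering of $V$ $d$ times in a row. The list has length $k|E|$, so it can be cut into $r$ intervals whose lengths are multiples of $k$ and at most $n$. Hence $q(H)\le r$. It remains to check that Theorem~\ref{thm:main} applies. Put $p_0=p(H)$. By regularity,
\begin{equation}\label{eq:P}
P(u,v)=\frac{e(\{u\},\{v\},V,\dots,V)}{p_0n^{k-1}}\le\frac1{p_0n}.
\end{equation}

In Theorem~\ref{thm:design} we have $P(u,v)=1/(n-1)$ for $u\ne v$. So (M2) holds, and (M3) holds with $j=1$.

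In Theorem~\ref{thm:eig}, (M1) is immediate. Let $J$ have all entries $1/n$. Taking $f_3,\dots,f_k$ constant in the definition of $\lambda(H)$ shows that $P-J$ has spectral norm at most $\eps p^\gamma$. So the entries of $P$ are at most $\min\{1/(pn),\,1/n+p^\gamma\}=n^{-\Omega_\gamma(1)}$, which gives (M2). By \eqref{eq:P}, each row of $P$ has $\ell^2$ norm at most $(pn)^{-1/2}$. So each row of $P^j-J=P(P-J)^{j-1}$ has $\ell^1$ norm at most $p^{-1/2}(\eps p^\gamma)^{j-1}$. This is at most $\eps$ for $j=1+\lceil1/(2\gamma)\rceil$, which gives (M3).

In Theorem~\ref{thm:pseudo} we have $p_0=(1\pm\eps)p$, so (M2) follows from \eqref{eq:P} when $C$ is large. Sets with $\prod|A_i|<\eps n^k$ can be enlarged to have product between $\eps n^k$ and $2\eps n^k$, and it follows that $H$ is $O(\eps)$-uniform. For (M3), let $|A|\ge\sqrt\eps\,n$ and
\[
B=\{w:P(w,A)>(1+3\eps)|A|/n\}.
\]
If $B\ne\emptyset$, then $e(B,A,V,\dots,V)>(1+\eps)p|B||A|n^{k-2}$. Pseudo-randomness therefore forces $|B|<\sqrt\eps\,pn$. By \eqref{eq:P}, $P(v,B)\le2\sqrt\eps$ for all $v$, and so $P^2(v,A)\le|A|/n+O(\sqrt\eps)$. Smaller sets $A$ satisfy the same bound, as we may enlarge them. Thus (M3) holds with $j=2$ and error $O(\sqrt\eps)$.
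\end{proof}

\end{document}
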